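\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\fP}{\mathfrak P}
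\newcommand{\tG}{\widetilde G}
\newcommand{\ttau}{\widetilde\tau}
\newcommand{\cj}{{}^\sigma}

\begin{document}

\title{Galois conjugates of cuspidal representations of irregular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Clozel conjectured that $\Aut(\C)$ permutes the algebraic cuspidal representations of $\GL_n$, and proved this for the regular ones. We prove the conjecture, for all $n$ and at all finite places, for the odd polarizable representations over CM and totally real fields in which each weight occurs at most twice. We also prove it, at almost all places, for a class of essentially self-dual representations whose middle weight may occur three times. The proof uses the interior coherent cohomology of Shimura varieties and the endoscopic classification. The analogous statement for $\SL_2$ is false, already in weight one.
\end{abstract}

\maketitle
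\tableofcontents

\section*{Introduction}

A motive over a number field $F$, with coefficients in a number field $E$, has one $L$-function for each embedding of $E$ into $\C$. If the motive is absolutely irreducible, each of these functions should come from a cuspidal representation of a linear group over $F$. Such representations should therefore be permuted by $\Aut(\C)$, although they are defined by analytic conditions that a discontinuous automorphism has no evident reason to respect.

Clozel made this expectation precise in 1990. Let $\pi$ be a cuspidal representation of $\GL_n(\A_F)$. Its infinitesimal character is a family of multisets $p_\iota(\pi)$ of $n$ complex numbers, the \emph{weights}, indexed by the embeddings $\iota\colon F\to\C$. One calls $\pi$ \emph{algebraic} if all its weights lie in $\frac{n-1}2+\Z$, and \emph{regular} if no $p_\iota(\pi)$ has a repeated element. For a smooth complex representation $V$ and $\sigma\in\Aut(\C)$, put $\cj V=\C\otimes_{\sigma,\C}V$.

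\begin{conjecture}[{\cite[\S3]{Clo}}]
If $\pi$ is cuspidal and algebraic, then $\pi_f$ is defined over a number field, and for every $\sigma\in\Aut(\C)$ there is a cuspidal representation $\cj\pi$ such that
\begin{equation}\label{eq:conj}
(\cj\pi)_v\simeq\cj(\pi_v)\quad(v\nmid\infty),\qquad p_{\sigma\iota}(\cj\pi)=p_\iota(\pi)\quad(\iota\colon F\to\C).
\end{equation}
\end{conjecture}

For $n=1$ this is a theorem of Weil. Clozel proved it for all regular $\pi$ \cite[Th\'eor\`eme 3.13]{Clo}, using the Betti cohomology of $\GL_n$, to which irregular representations do not contribute. In this article we prove the conjecture for a class of irregular representations in every degree.

The classical irregular cases are the modular forms of weight one \cite{DS} and the Hilbert modular forms of partial weight one \cite{Shi}. Blasius, Harris and Ramakrishnan \cite{BHR} studied rationality and Galois conjugation for non-degenerate limits of discrete series on groups with a Shimura variety. Their results concern representations of those groups, and do not say that a cuspidal transfer to $\GL_n$ remains cuspidal after conjugation. For cohomological representations of unitary groups, see also \cite[\S4]{GHL}. Fakhruddin and Pilloni \cite[\S9]{FP} isolated the \emph{weakly regular, odd, polarizable} representations of $\GL_n$ and realized them in coherent cohomology, so the algebraicity of their Satake parameters is known. Recently Clozel, Kret and Ta\"ibi \cite[Proposition 8.5]{CKT} constructed cuspidal conjugates, matching at the unramified places, of the orthogonal self-dual representations of $\GL_{2n}$ with integral weights that are distinct except for a double weight $0$. Their result holds over any number field. It uses the Betti cohomology of $\mathrm{SO}_{2n}$, for which these weights are regular. Here any number of weights may be repeated, and the infinitesimal character is in general singular on the classical group as well.

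\bigskip

We now state the results. A representation is \emph{weakly regular} if every element of every $p_\iota$ has multiplicity at most two. Oddness is a condition on the sign of the polarization (Definition~\ref{def:odd}). For $\GL_2$ over $\Q$ it admits the forms of weight one and excludes the even Maass forms of eigenvalue $1/4$. CM fields are always totally imaginary.

\begin{thmx}[Theorem~\ref{thm:CM}]\label{thm:A}
Let $F$ be a CM field and $\pi$ an algebraic, weakly regular, odd polarizable cuspidal representation of $\GL_n(\A_F)$. For every $\sigma\in\Aut(\C)$ there is a cuspidal representation $\cj\pi$ satisfying \eqref{eq:conj}.
\end{thmx}

\begin{thmx}[Theorem~\ref{thm:real}]\label{thm:B}
The same statement holds when $F$ is totally real.
\end{thmx}

Our next result goes beyond weak regularity. It applies, for instance, to the standard transfer of a Siegel cusp form of genus $m$ and weight $m$, when that transfer is cuspidal.

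\begin{thmx}[Theorem~\ref{thm:three}]\label{thm:C}
Let $F$ be totally real, $n$ odd, and $\pi$ an algebraic, essentially self-dual cuspidal representation of $\GL_n(\A_F)$. Suppose that at every real place the middle weight has multiplicity at most three, the other weights have multiplicity at most two, and no character of $W_\R$ occurs three times in the Langlands parameter. Then for every $\sigma\in\Aut(\C)$ there is a cuspidal representation $\cj\pi$ satisfying \eqref{eq:conj} for all $\iota$ and almost all $v$.
\end{thmx}

In all three cases we deduce that the Hecke field is a totally real or CM number field (Corollary~\ref{cor:field}). The conjecture thus holds in full for the representations of Theorems~\ref{thm:A} and~\ref{thm:B}. We prove nothing about irregular representations without a polarization, or about even Maass forms.

The last statement is elementary and may be known to experts. It shows that the conjecture does not extend word for word to other groups, and it is the reason why similitude groups appear in the proof.

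\begin{thmx}[Theorem~\ref{thm:SL2}]\label{thm:D}
There are a cuspidal representation $\tau$ of $\SL_2(\A_\Q)$, with $\tau_\infty$ a limit of discrete series, and $\sigma\in\Aut(\C)$, such that $\cj\tau_f$ is not the finite part of any cuspidal representation.
\end{thmx}

\bigskip

The proofs of Theorems~\ref{thm:A} and~\ref{thm:C} follow the same steps.
\begin{enumerate}
\item After a twist, and possibly after adding a Hecke character, $\pi$ descends to $\mathrm U(m,m)$ or $\Sp_{2m}$. The descent is a non-degenerate limit of discrete series at infinity.
\item An extension to the similitude group occurs in the interior coherent cohomology of a Shimura variety defined over $\Q$.
\item Its conjugate by $\sigma$ occurs in interior cohomology too, hence in the discrete spectrum.
\item The Arthur parameter of this conjugate is trivial on $\SL_2$, and has the expected weights.
\item Once the added character is removed, the parameter consists of a single cuspidal representation.
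\end{enumerate}
Steps (1)--(3) are the methods of \cite{Har,BHR,FP}. In steps (4) and (5) we use two arguments from the proof of \cite[Proposition 8.5]{CKT}: the absence of two Satake eigenvalues with ratio $q$ is an algebraic condition, and cuspidality can be obtained by induction on the degree. In odd degree that induction would be circular, since step (1) raises the degree. We avoid this by comparing two different added characters. Quadratic base changes then give the remaining finite places in Theorem~\ref{thm:A}, and give Theorem~\ref{thm:B}.

\bigskip

\noindent\textbf{Caveat.} Theorems~\ref{thm:A}--\ref{thm:C} use the classification of Arthur \cite{Art} and Mok \cite{Mok}, in the form recalled in Theorem~\ref{thm:class}. By \cite{AGIKMS}, the only outstanding input to these works was the twisted weighted fundamental lemma. A proof of it is given in the recent preprint \cite{HD}.

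\section{Weights and polarizations}\label{sec:weights}

Write $\pi[s]=\pi\otimes|\det|^s$. By the purity lemma \cite[Lemme 4.9]{Clo}, an algebraic cuspidal representation $\pi$ determines an integer $w=w(\pi)$ such that $\pi[w/2]$ is unitary and tempered at infinity. The sum of all the weights of $\pi$ is $-n[F:\Q]w/2$.

We use two theorems of Jacquet and Shalika \cite{JS}. The cuspidal constituents of an isobaric representation are determined by almost all of its local components. The Satake eigenvalues $\alpha$ of a unitary cuspidal representation at an unramified place $v$ satisfy
\begin{equation}\label{eq:JS}
q_v^{-1/2}<|\alpha|<q_v^{1/2}.
\end{equation}

We also use base change for a quadratic extension $L/F$ with character $\eta$ \cite[Ch.~3, Theorems 3.1, 4.2, 5.1]{AC}. For $\pi$ cuspidal, $\pi_L$ is isobaric, $p_\iota(\pi_L)=p_{\iota|F}(\pi)$, and the components of $\pi_L$ above a split place $v$ are isomorphic to $\pi_v$. The representation $\pi_L$ is cuspidal unless $\pi\simeq\pi\otimes\eta$. For a given $\pi$ this excludes only finitely many $L$, since $\eta$ must then be unramified wherever $\pi$ is. A Galois-invariant cuspidal representation over $L$ is the base change of exactly two cuspidal representations, $\rho$ and $\rho\otimes\eta$.

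Let $F$ be a CM field with maximal totally real subfield $F^+$ and complex conjugation $c$. A cuspidal $\pi$ with $\pi^c\simeq\pi^\vee$ has \emph{sign} $\pm1$ if the partial Asai function $L^S(s,\pi,\As^\pm)$ has a pole at $s=1$. Similarly, put $R_+=\mathrm{Sym}^2$ and $R_-=\wedge^2$. A pair $(\pi,\chi)$ with $\pi\simeq\pi^\vee\otimes\chi$ has \emph{type} $\pm1$ if $L^S(s,\pi,R_\pm\otimes\chi^{-1})$ has a pole at $s=1$. For unitary data, no Asai function and no twisted square function vanishes at $s=1$ \cite{Sha81,Sha97}. Hence the sign and the type exist and are unique.

The following is the oddness condition of \cite[\S9]{FP}, in a form convenient here.

\begin{definition}\label{def:odd}
An algebraic cuspidal representation $\pi$ of $\GL_n(\A_F)$ is \emph{odd polarizable} in either of the following cases.
\begin{enumerate}
\item $F$ is CM, and for some algebraic Hecke character $\mu$ the twist $\pi\otimes\mu$ is conjugate self-dual of sign $(-1)^{n-1}$.
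\item $F$ is totally real, $\pi\simeq\pi^\vee\otimes\chi$ for an algebraic Hecke character $\chi$, and $\chi_v(-1)=\varepsilon(-1)^{n-1+w(\pi)}$ for all $v\mid\infty$, where $\varepsilon$ is the type of $(\pi,\chi)$.
\end{enumerate}
\end{definition}

The next two lemmas are standard.

\begin{lemma}\label{lem:char}
Let $F$ be CM, $\theta$ a Hecke character of $F^+$, and $\mu_\infty$ a character of $F_\infty^\times$ extending $\theta_\infty$. There is a Hecke character of $F$ extending both $\theta$ and $\mu_\infty$.
\end{lemma}

\begin{proof}
Choose a $c$-stable compact open subgroup $U\subset\A_{F,f}^\times$ that contains no nontrivial root of unity of $F$, and such that $\theta$ is trivial on $U\cap\A_{F^+,f}^\times$. Then $\theta$ and $\mu_\infty$ define a character of $H=\A_{F^+}^\times F_\infty^\times U$ trivial on $U$. If $x\in F^\times\cap H$, then $x/x^c$ is a unit lying in $U$ whose conjugates all have absolute value $1$. So $x=x^c$, and the character is trivial on $x$. It therefore extends to the open subgroup of finite index $F^\times H$, trivially on $F^\times$, and then to $\A_F^\times$.
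\end{proof}

\begin{lemma}\label{lem:BCodd}
Let $F$ be totally real, $\pi$ odd polarizable, and $K/F$ a CM quadratic extension such that $\pi_K$ is cuspidal. Then $\pi_K$ is odd polarizable.
\end{lemma}

\begin{proof}
Let $\eta$ be the character of $K/F$, and choose $j$ with $(-1)^j=\varepsilon(-1)^{n-1}$. At every real place $\chi^{-1}\eta^j$ is the character $x\mapsto x^{w(\pi)}$. By Lemma~\ref{lem:char} it extends to an algebraic Hecke character $\mu$ of $K$, and $\pi_K\otimes\mu$ is conjugate self-dual. On Satake parameters,
\[
\As^+(\pi_K\otimes\mu)=\bigl(\mathrm{Sym}^2\pi\oplus(\wedge^2\pi\otimes\eta)\bigr)\otimes\chi^{-1}\eta^j,\qquad\As^-=\As^+\otimes\eta.
\]
By the choice of $j$, this gives
\[
L^S\bigl(s,\pi_K\otimes\mu,\As^{(-1)^{n-1}}\bigr)=L^S(s,\pi,R_\varepsilon\otimes\chi^{-1})\,L^S(s,\pi,R_{-\varepsilon}\otimes\chi^{-1}\eta).
\]
At $s=1$ the first factor has a pole and the second does not vanish.
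\end{proof}

\section{Action of \texorpdfstring{$\Aut(\C)$}{Aut(C)} on Satake parameters}

Fix $\delta\in\{0,1\}$, and put $e_n=(n-1+\delta)/2$. If a cuspidal representation $\pi$ of degree $n$ has weights in $\frac\delta2+\Z$, then $\pi[e_n]$ is algebraic. For a finite place $v$ and a smooth representation $\pi_v$ of $\GL_n(F_v)$, we accordingly set
\[
\sigma_\delta(\pi_v)=\cj(\pi_v[e_n])[-e_n]=\cj\pi_v\otimes(\epsilon_\sigma\circ\det)^{n-1+\delta},
\qquad\epsilon_\sigma(x)=\frac{\sigma(|x|^{1/2})}{|x|^{1/2}}\in\{\pm1\}.
\]
This is an action of $\Aut(\C)$. It is the untwisted action when $\delta\equiv n-1\pmod2$. We write $t(\pi_v)$ for the Satake parameter of an unramified $\pi_v$.

\begin{lemma}\label{lem:local}
The operation $\sigma_\delta$ preserves genericity and commutes with normalized parabolic induction. If $\pi_v$ is unramified, then
\begin{equation}\label{eq:satake}
t(\sigma_\delta(\pi_v))=\epsilon_\sigma(\varpi_v)^\delta\,\sigma(t(\pi_v)).
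\end{equation}
In particular $\sigma_\delta$ commutes with unramified base change.
\end{lemma}

\begin{proof}
A $\psi$-Whittaker functional on $\pi_v$ gives a $(\sigma\circ\psi)$-Whittaker functional on $\cj\pi_v$, and for $\GL_n$ genericity does not depend on $\psi$. Unnormalized induction commutes with $\sigma$. So for $\pi_1,\pi_2$ of degrees $n_1,n_2$ we have
\[
\cj(\pi_1\times\pi_2)=(\cj\pi_1\otimes\epsilon_\sigma^{n_2})\times(\cj\pi_2\otimes\epsilon_\sigma^{n_1}).
\]
Twisting by $\epsilon_\sigma^{n_1+n_2-1+\delta}$ gives the compatibility with induction. This reduces \eqref{eq:satake} to $n=1$, where it is the definition. An unramified extension of degree $f$ raises both $t(\pi_v)$ and $\epsilon_\sigma(\varpi_v)$ to the power $f$.
\end{proof}

Let $\Pi$ and $\Pi'$ be isobaric. We call $\Pi'$ a \emph{weak $\sigma_\delta$-conjugate} of $\Pi$ if $\Pi'_v\simeq\sigma_\delta(\Pi_v)$ for almost all $v$. It is unique if it exists. The next lemma is the inductive argument of \cite[Proposition 8.5]{CKT}.

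\begin{lemma}\label{lem:cusp}
Let $\pi$ be cuspidal, with weak $\sigma_\delta$-conjugate $\pi'_1\boxplus\dots\boxplus\pi'_r$, the $\pi'_i$ being cuspidal. If every $\pi'_i$ has a weak $(\sigma^{-1})_\delta$-conjugate, then $r=1$.
\end{lemma}

\begin{proof}
By \eqref{eq:satake}, the isobaric sum of these $r$ conjugates agrees with $\pi$ at almost all places. It is therefore equal to $\pi$.
\end{proof}

\section{Arthur parameters and limits of discrete series}

Let $m\ge1$, and let $G$ be the isometry group of the form on $F^{2m}$ with matrix $J=\left(\begin{smallmatrix}0&1_m\\-1_m&0\end{smallmatrix}\right)$, in one of the following two cases.
\begin{itemize}
\item[(U)] $F$ is CM and the form is skew-Hermitian, so that $G$ is the quasi-split unitary group over $F^+$. We put $N=2m$ and $\delta=1$.
\item[(S)] $F=F^+$ is totally real and the form is alternating, so that $G=\Sp_{2m}$. We put $N=2m+1$ and $\delta=0$.
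\end{itemize}
We also regard $G$ as a group over $\Q$. Local parameters of $G$ are identified with their standard transfers to $\GL_N$ over $F$.

A \emph{generic parameter} for $G$ is an isobaric representation $\Pi=\pi_1\boxplus\dots\boxplus\pi_r$ of $\GL_N(\A_F)$ whose constituents are distinct, unitary and cuspidal, with the following property. In case (U), each $\pi_i$ is conjugate self-dual of sign $-1$. In case (S), each $\pi_i$ is self-dual with $(\pi_i,1)$ of type $+1$, and the central character of $\Pi$ is trivial.

\begin{theorem}\label{thm:class}
\leavevmode
\begin{enumerate}
\item A discrete automorphic representation $\tau$ of $G$ has a parameter $\bigoplus_i\pi_i\otimes\mathrm{sp}(d_i)$, with the $\pi_i$ unitary and cuspidal. For almost all places $u$ of $F$, the transfer of $\tau$ at $u$ has Satake parameter
\[
\bigoplus_i\ \bigoplus_{j=0}^{d_i-1}q_u^{(d_i-1)/2-j}\,t(\pi_{i,u}).
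\]
\item If all $d_i$ equal $1$, then $\Pi=\boxplus_i\pi_i$ is a generic parameter, and every $\tau_v$ lies in the local packet defined by $\Pi$.
\item Every generic parameter is the parameter of a cuspidal representation of $G$.
\end{enumerate}
\end{theorem}

For (1) and (2), see \cite[Theorems 1.5.2, 1.5.3]{Art} and \cite[Theorems 2.5.2, 2.5.4]{Mok}. Part (3) is automorphic descent \cite{GRS}.

We need two consequences of (2). First, in case (U), if $v$ splits in $F$ and $u\mid v$, then $G(F^+_v)=\GL_N(F_u)$ and $\tau_v\simeq\Pi_u$. Second, an embedding $\iota$ of $F$ identifies a direct factor of $G_\C$ with $\GL_{2m}$ or $\Sp_{2m}$. The infinitesimal character of $\tau_\infty$ on this factor, read in the standard representation of the dual group, is a multiset $p_\iota(\tau)$ of $N$ numbers. Infinitesimal characters can be read off from Langlands parameters, so
\begin{equation}\label{eq:infchar}
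p_\iota(\tau)=p_\iota(\Pi).
\end{equation}

\begin{definition}\label{def:coh}
A generic parameter $\Pi$ is \emph{of coherent type} if its weights lie in $\frac\delta2+\Z$ and, in case (U), it is weakly regular. In case (S) we require instead that at each real place:
\begin{itemize}
\item[(T)] the weight $0$ has multiplicity at most three, the other weights have multiplicity at most two, and neither $1$ nor $\sgn$ occurs three times in the Langlands parameter.
\end{itemize}
\end{definition}

Such a $\Pi$ is tempered at infinity, by the purity lemma applied to its constituents. Recall that a limit of discrete series $\pi(\lambda,C)$, with $\lambda$ in the closure of the Weyl chamber $C$, is \emph{non-degenerate} if $\lambda$ is orthogonal to no compact root. We count the discrete series among these.

\begin{lemma}\label{lem:limit}
If the parameter of $\tau$ is of coherent type, then $\tau_v$ is a non-degenerate limit of discrete series for every $v\mid\infty$.
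\end{lemma}

\begin{proof}
In case (U) the local parameter is $\bigoplus_{i=1}^{N}(z/\bar z)^{p_i}$ with $p_i\in\frac{N-1}2+\Z$. In case (S), put $I_p=\mathrm{Ind}_{\C^\times}^{W_\R}(z/\bar z)^p$ for $p\in\Z_{\ge0}$, so that $I_0=1\oplus\sgn$ and $\det I_p=\sgn$. By (T) and the condition on the determinant, the parameter is $\bigoplus_{i=1}^mI_{p_i}\oplus\sgn^m$. In both cases the packet consists of nonzero limits of discrete series $\pi(\lambda,C)$ \cite[\S4]{She}.

The roots orthogonal to $\lambda$ form a root system with a basis of $C$-simple roots. By the hypothesis on multiplicities, this system is a product of copies of $A_1$. So every root orthogonal to $\lambda$ is $C$-simple up to sign. But $\pi(\lambda,C)$ vanishes if a compact $C$-simple root is orthogonal to $\lambda$ \cite[Theorem 1.1]{KZ}.
\end{proof}

\section{Coherent cohomology and the discrete spectrum}

\subsection{The similitude group}
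Let $\tG$ be the group over $\Q$ of similitudes of $J$ with multiplier in $\mathbb G_m$. Then $\tG=G\rtimes d(\mathbb G_m)$, where $d(x)=\mathrm{diag}(x1_m,1_m)$. With $\R_{>0}$ embedded in the centre, the map $(g,x)\mapsto g\,d(x)$ gives
\begin{equation}\label{eq:components}
G(\Q)\backslash G(\A)\times\widehat\Z^\times\ \xrightarrow{\ \sim\ }\ \tG(\Q)\R_{>0}\backslash\tG(\A).
\end{equation}
Say that an automorphic representation $\tau$ of $G$ \emph{lies under} an automorphic representation $\ttau$ of $\tG$ if $\tau$ is a quotient of $\ttau|_G$.

\begin{lemma}\label{lem:sim}
\leavevmode
\begin{enumerate}
\item Every cuspidal $\tau$ lies under a cuspidal $\ttau$ on which $\R_{>0}$ acts by any prescribed character.
\item Under every discrete $\ttau$ lies a discrete $\tau$.
\item If $\tau$ lies under $\ttau$, then for every $p\le\infty$ the restriction of $\ttau_p$ to $G(\Q_p)$ is a finite direct sum of conjugates of $\tau_p$ by elements of $d(\Q_p^\times)$, and $\tau_p$ is one of the summands.
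\end{enumerate}
\end{lemma}

\begin{proof}
Fix a character of $\R_{>0}$. By \eqref{eq:components}, an automorphic form on $\tG$ with this character is a locally constant family of automorphic forms on $G$, indexed by $\widehat\Z^\times$. It is cuspidal, or square-integrable modulo $\R_{>0}$ after a twist, exactly when all members of the family are so. Thus restriction to $G$ is surjective on cusp forms. It is also nonzero on every $\ttau$, as one sees by translating by some $d(x)$. The spaces of cusp forms and of square-integrable forms are semisimple, which gives (1) and (2). Part (3) is Clifford theory for the open normal subgroup $\Q_p^\times G(\Q_p)$, which has finite index.
\end{proof}

\subsection{Interior cohomology}
The homomorphism $h(a+ib)=a+bJ$ defines a Shimura datum of PEL type for $\tG$. It factors through $\GL_{2,\Q}\subset\tG$, so the reflex field is $\Q$. The compact dual $\check X$ is the quotient of $\tG$ by the Siegel parabolic subgroup. The stabilizer of $h$ in $\tG(\R)$ is $K_h=K\times\R_{>0}$, with $K$ maximal compact in $G(\R)$. Let $\fP$ be the Lie algebra of the stabilizer in $\tG_\C$ of the corresponding point of $\check X(\C)$.

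An irreducible algebraic representation $W$ of $K_{h,\C}$ is the fibre at this point of an irreducible $\tG_\C$-equivariant vector bundle $\cV$ on $\check X_\C$. The latter defines an automorphic vector bundle, with canonical and subcanonical extensions to the toroidal compactifications. Let $H^q_!(\cV)$ be the image of subcanonical cohomology in canonical cohomology, in the limit over all levels. It is an admissible representation of $\tG(\A_f)$. Put
\[
H^q(\ttau_\infty,\cV)=H^q(\fP,K_h;\ttau_\infty\otimes W).
\]
Since $\tG$ and $\check X$ are defined over $\Q$, base change along $\sigma$ gives another equivariant bundle $\cj\cV$. Only finitely many isomorphism classes arise in this way.

\begin{theorem}\label{thm:harris}
\leavevmode
\begin{enumerate}
\item If $\tau_\infty$ is a non-degenerate limit of discrete series of $G(\R)$, there are $q$ and an irreducible representation $W_0$ of $K$ with $H^q(\fP\cap\mathfrak g,K;\tau_\infty\otimes W_0)\ne0$, where $\mathfrak g=\mathrm{Lie}\,G_\C$.
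\item If $\ttau$ is cuspidal and $H^q(\ttau_\infty,\cV)\ne0$, then $\ttau_f$ embeds in $H^q_!(\cV)$.
\item Every irreducible subrepresentation of $H^q_!(\cV)$ is the finite part of a discrete $\ttau$ with $H^q(\ttau_\infty,\cV)\ne0$.
\item $\cj H^q_!(\cV)\simeq H^q_!(\cj\cV)$ for all $\sigma\in\Aut(\C)$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 3.4]{Har}, and rests on work of Schmid and Williams. Parts (2) and (3) are \cite[Theorem 5.3]{Har}. Part (4) expresses the rationality of automorphic bundles and of their extensions; see \cite[\S2]{Har} and \cite{BHR}. Note that (3) gives only a discrete representation, with no assertion of cuspidality or temperedness.

\begin{lemma}\label{lem:wigner}
Let $\tau$ and $\tau'$ lie under $\ttau$ and $\ttau'$. Suppose that $H^q(\ttau_\infty,\cV)$ and $H^q(\ttau'_\infty,\cj\cV)$ are nonzero. Then $p_{\sigma\iota}(\tau')=\sigma(p_\iota(\tau))$ for all $\iota$. In case (S), the element $-1$ acts by the same sign on the real components $\tau'_{\sigma\iota}$ and $\tau_\iota$.
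\end{lemma}

\begin{proof}
Let $\widetilde{\mathfrak g}=\mathrm{Lie}\,\tG_\C$ and $M(\cV)=U(\widetilde{\mathfrak g})\otimes_{U(\fP)}W^\vee$. Then
\[
H^q(\ttau_\infty,\cV)=\mathrm{Ext}^q_{\widetilde{\mathfrak g},K_h}(M(\cV),\ttau_\infty).
\]
By Wigner's lemma, $\ttau_\infty$ has the infinitesimal character $\chi_\cV$ of the generalized Verma module $M(\cV)$. Likewise the centre of $G(\R)$ acts on $\ttau_\infty$ as it does on $W^\vee$.

The group $\tG(\C)$ acts transitively on $\check X(\C)$. So both characters can be computed from the fibre of $\cV$ at any point, in particular at a rational point. Hence $\chi_{\cj\cV}=\sigma\circ\chi_\cV\circ\sigma^{-1}$, and the same formula holds for the character of the centre. Finally, $\sigma$ carries the factor of $G_\C$ indexed by $\iota$ to the factor indexed by $\sigma\iota$, by acting on matrix entries, and the Harish-Chandra isomorphism is defined over $\Q$.
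\end{proof}

\subsection{Conjugation of parameters}

\begin{proposition}\label{prop:main}
Let $\Pi$ be a generic parameter of coherent type. For every $\sigma\in\Aut(\C)$, it has a weak $\sigma_\delta$-conjugate $\Pi'$, which is again a generic parameter of coherent type. Moreover:
\begin{enumerate}
\item $p_{\sigma\iota}(\Pi')=p_\iota(\Pi)$ for all $\iota$;
\item in case (U), $\Pi'_u\simeq\sigma_1(\Pi_u)$ at every finite place $u$ that is split over $F^+$;
\item as $\sigma$ varies only finitely many $\Pi'$ occur, and the finite set of places where $\Pi'_u\not\simeq\sigma_\delta(\Pi_u)$ stays inside a fixed finite set.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a cuspidal $\tau$ with parameter $\Pi$. Lemma~\ref{lem:limit} and Theorem~\ref{thm:harris}(1) provide $q$ and $W_0$. The group $K_{h,\C}$ is the product of $K_\C$ and the scalars $\mathbb G_m$, which meet in $\{\pm1\}$. So $W_0$ extends to an algebraic representation $W$ of $K_{h,\C}$; let $\cV$ be the associated bundle. By Lemma~\ref{lem:sim}, $\tau$ lies under a cuspidal $\ttau$ on which $\R_{>0}$ acts as on $W^\vee$, and then $H^q(\ttau_\infty,\cV)\ne0$.

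By Theorem~\ref{thm:harris}(2)--(4), there is a discrete $\ttau'$ with
\[
\ttau'_f\simeq\cj\ttau_f,\qquad H^q(\ttau'_\infty,\cj\cV)\ne0.
\]
Choose a discrete $\tau'$ under $\ttau'$. By Lemma~\ref{lem:sim}(3), for every finite place $v\mid p$ of $F^+$,
\begin{equation}\label{eq:dconj}
\tau'_v\ \text{ is conjugate to }\ \cj\tau_v\ \text{ by an element of }d(\Q_p^\times).
\end{equation}
Let $\bigoplus_i\pi'_i\otimes\mathrm{sp}(d_i)$ be the parameter of $\tau'$.

\emph{The finite places.} In case (U), let $v$ be split and $u\mid v$. Then $d(\Q_p^\times)$ acts on $G(F^+_v)=\GL_N(F_u)$ by inner automorphisms. Since $N$ is even, we get
\begin{equation}\label{eq:split}
\tau'_v\simeq\cj\Pi_u=\sigma_1(\Pi_u).
\end{equation}
Now let $v$ be a finite place where all the data are unramified, inert in case (U), and let $u\mid v$. The representation $\tau_v$ is a subquotient of a principal series $\chi_1\times\dots\times\chi_m\rtimes1$, where the $\chi_i$ are unramified characters of $F_u^\times$. Its transfer has Satake eigenvalues $\chi_i(\varpi_u)^{\pm1}$, together with $1$ in case (S).

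The square root of the modulus character of the Borel subgroup takes rational values. In case (S) this is because the half-sum of the positive roots is integral, and in case (U) because $q_u$ is a square. So $\cj\tau_v$ is a subquotient of the principal series attached to the characters $\sigma\circ\chi_i$. So is $\tau'_v$ by \eqref{eq:dconj}, since $d(\Q_p^\times)$ normalizes the Borel subgroup and centralizes the diagonal torus. Also $\epsilon_\sigma(\varpi_u)^\delta=1$ in both cases. Together with \eqref{eq:split}, this shows that for almost all places $u$ of $F$,
\begin{equation}\label{eq:compare}
\bigoplus_i\ \bigoplus_{j=0}^{d_i-1}q_u^{(d_i-1)/2-j}\,t(\pi'_{i,u})=\epsilon_\sigma(\varpi_u)^\delta\,\sigma(t(\Pi_u)).
\end{equation}

\emph{The parameter is generic.} If some $d_i\ge2$, two eigenvalues on the left of \eqref{eq:compare} have ratio $q_u$. Applying $\sigma^{-1}$, so do two eigenvalues of $t(\Pi_u)$. This contradicts \eqref{eq:JS}. Thus $\Pi'=\boxplus_i\pi'_i$ is a generic parameter, and it is the weak $\sigma_\delta$-conjugate of $\Pi$. Assertion (2) now follows from \eqref{eq:split}.

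\emph{The infinite places.} The weights of $\Pi$ are rational, so (1) follows from \eqref{eq:infchar} and Lemma~\ref{lem:wigner}. In particular $\Pi'$ is tempered at infinity. In case (U) it is of coherent type.

In case (S) we must still check the last clause of (T) when $0$ has multiplicity three in $p_\iota(\Pi)$. There are exactly two tempered parameters with these weights and with determinant $1$, namely
\[
\phi_0\oplus\nu\oplus\nu,\qquad\nu\in\{1,\sgn\},\qquad\phi_0=\bigoplus_{i=1}^{m-1}I_{p_i}\oplus\sgn^{m-1}.
\]
The corresponding packet consists of the constituents of the representations $\nu\rtimes\tau_0$ induced from $\GL_1(\R)\times\Sp_{2m-2}(\R)$, with $\tau_0$ in the packet of $\phi_0$. All these $\tau_0$ have the same central character $\omega_0$. So $-1$ acts on the packet by $\nu(-1)\omega_0(-1)$, and this sign determines $\nu$. By Lemma~\ref{lem:wigner} we get $\Pi'_{\sigma\iota}\simeq\Pi_\iota$, which proves (T).

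\emph{Finiteness.} All the $\cj\ttau_f$ have nonzero invariants under one compact open subgroup, and they embed in finitely many admissible representations $H^q_!(\cj\cV)$. Hence there are only finitely many pairs $(\cj\ttau_f,\cj\cV)$ up to isomorphism. We may choose $\tau'$ to depend only on this pair. The places excluded in \eqref{eq:compare} depend only on $\tau$ and $\tau'$, which proves (3).
\end{proof}

\section{CM fields}

In this section $F$ is CM and $\delta=1$. Let $\cS_n(F)$ be the set of cuspidal representations of $\GL_n(\A_F)$ that are conjugate self-dual of sign $-1$ and weakly regular, with weights in $\frac12+\Z$. The cuspidal constituents of a generic parameter of coherent type belong to these sets.

The set $\cS_1(F)$ consists of the Hecke characters whose restriction to $\A_{F^+}^\times$ is the quadratic character of $F/F^+$. By Lemma~\ref{lem:char}, it has elements with arbitrary half-integral weights, subject only to $p_{\iota c}=-p_\iota$.

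\subsection{The split places}

\begin{proposition}\label{prop:S}
Every $\pi\in\cS_n(F)$ has a weak $\sigma_1$-conjugate $\pi'\in\cS_n(F)$. It satisfies $p_{\sigma\iota}(\pi')=p_\iota(\pi)$ for all $\iota$, and $\pi'_u\simeq\sigma_1(\pi_u)$ at every finite place $u$ that is split over $F^+$. Only finitely many $\pi'$ occur as $\sigma$ varies.
\end{proposition}

\begin{proof}
We argue by induction on $n$, for all $\sigma$ at once. For $n=1$, apply Weil's theorem to the algebraic character $\pi[1/2]$. This gives $\pi'$ with $\pi'_u=\sigma_1(\pi_u)$ at all finite places. It lies in $\cS_1(F)$ because $|x|_F^{1/2}$ is rational for $x\in\A_{F^+,f}^\times$.

Let $n$ be even. Then $\pi$ is a generic parameter of coherent type. Proposition~\ref{prop:main} gives a conjugate $\pi'$ with all the required properties, except possibly cuspidality. If $\pi'$ had several constituents, they would have degree less than $n$, and hence weak $(\sigma^{-1})_1$-conjugates by induction. This contradicts Lemma~\ref{lem:cusp}.

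Let $n\ge3$ be odd. Choose distinct $\xi_1,\xi_2\in\cS_1(F)$ whose weights, at every $\iota$, do not belong to $p_\iota(\pi)$. Let $\xi'_1\ne\xi'_2$ be their conjugates. Each $\Pi_j=\pi\boxplus\xi_j$ is a generic parameter of coherent type; let $\Pi'_j$ be its conjugate. Both sides of
\[
\Pi'_1\boxplus\xi'_2=\Pi'_2\boxplus\xi'_1
\]
are weak $\sigma_1$-conjugates of $\pi\boxplus\xi_1\boxplus\xi_2$, so the equality holds. Therefore $\xi'_1$ is a constituent of $\Pi'_1$, and we can write $\Pi'_1=\pi'\boxplus\xi'_1$.

Cancelling $\xi_1'$ in the Satake parameters and in the weights, we see that $\pi'$ is a weak $\sigma_1$-conjugate of $\pi$ with the required weights. It has degree $n$, so induction and Lemma~\ref{lem:cusp} show as before that it is cuspidal. At a split place $u$, Proposition~\ref{prop:main}(2) and Lemma~\ref{lem:local} give
\[
\pi'_u\times\xi'_{1,u}\simeq\sigma_1(\pi_u)\times\xi'_{1,u}.
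\]
Thus $\pi'_u$ and $\sigma_1(\pi_u)$ have the same cuspidal support. Both are irreducible and generic, so they are isomorphic \cite[\S9]{Zel}. Finiteness follows from Proposition~\ref{prop:main}(3) applied to $\Pi_1$.
\end{proof}

\subsection{The remaining places}

\begin{proposition}\label{prop:all}
In Proposition~\ref{prop:S}, we have $\pi'_u\simeq\sigma_1(\pi_u)$ at every finite place $u$.
\end{proposition}

\begin{proof}
Let $u$ lie over a place $v$ of $F^+$ that does not split in $F$. By weak approximation there are infinitely many totally real quadratic extensions $L^+/F^+$ with $L^+\otimes_{F^+}F^+_v\simeq F_u$. Choose one such that $\pi_L$ is cuspidal, where $L=FL^+$. Since $L\otimes_{F^+}F^+_v\simeq F_u\times F_u$, a place $u_1$ of $L$ above $u$ is split both over $F$ and over $L^+$.

We check that $\pi_L\in\cS_n(L)$. Only the sign is in question. By Lemma~\ref{lem:char}, the character of $L^+/F^+$ extends to a Hecke character $\mu$ of $F$ of finite order. Then
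\[
L^S(s,\pi_L,\As^-)=L^S(s,\pi,\As^-)\,L^S(s,\pi\otimes\mu,\As^-).
\]
At $s=1$ the first factor has a pole and the second does not vanish, so the sign is $-1$.

Proposition~\ref{prop:S} over $L$ gives a conjugate $(\pi_L)'$. By Lemma~\ref{lem:local}, the base change $(\pi')_L$ is also a weak $\sigma_1$-conjugate of $\pi_L$. The two are therefore equal, and
\[
\pi'_u\simeq\bigl((\pi')_L\bigr)_{u_1}\simeq\sigma_1\bigl((\pi_L)_{u_1}\bigr)\simeq\sigma_1(\pi_u).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:CM}
Let $F$ be CM and $\pi$ an algebraic, weakly regular, odd polarizable cuspidal representation of $\GL_n(\A_F)$. For every $\sigma\in\Aut(\C)$ there is a cuspidal $\cj\pi$ satisfying \eqref{eq:conj}. Only finitely many $\cj\pi$ occur.
\end{theorem}

\begin{proof}
Take $\mu$ as in Definition~\ref{def:odd}. Put $\pi_0=\pi\otimes\mu$ if $n$ is even. If $n$ is odd, put $\pi_0=\pi\otimes\mu\xi$ with $\xi\in\cS_1(F)$; twisting by $\xi$ reverses the sign. In both cases $\pi_0\in\cS_n(F)$, and $\pi=\pi_0[n/2]\otimes\mu_0$ for an algebraic Hecke character $\mu_0$. By Propositions~\ref{prop:S} and~\ref{prop:all} and the definition of $\sigma_1$, we may take $\cj\pi=\pi'_0[n/2]\otimes\cj\mu_0$.
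\end{proof}

\section{Totally real fields}

\begin{theorem}\label{thm:real}
Theorem~\ref{thm:CM} also holds when $F$ is totally real.
\end{theorem}

\begin{proof}
We use the familiar method of varying a CM quadratic extension. Fix one such extension $K_1/F$, with character $\eta_1$, for which $\pi_{K_1}$ is cuspidal. By Lemma~\ref{lem:BCodd} and Theorem~\ref{thm:CM}, the cuspidal representation $\Pi_1=\cj(\pi_{K_1})$ exists. Its finite part is invariant under $\mathrm{Gal}(K_1/F)$, hence so is $\Pi_1$. It is therefore the base change of two cuspidal representations $\rho$ and $\rho\otimes\eta_1$. Both have the weights required by \eqref{eq:conj}.

Let $T$ be a finite set of finite places of $F$. We claim that one of these two representations is isomorphic to $\cj(\pi_v)$ at every $v\in T$. Choose a CM quadratic extension $K_2\ne K_1$ of $F$, split at all places of $T$, such that $\pi_{K_2}$ and $(\Pi_1)_{K_1K_2}$ are cuspidal. The last two conditions exclude only finitely many fields. Put $\Pi_2=\cj(\pi_{K_2})$.

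By Lemma~\ref{lem:local}, the base changes of $\Pi_1$ and $\Pi_2$ to $K_1K_2$ agree almost everywhere, so they are equal. Thus $\rho_{K_2}$ and $\Pi_2$ have the same cuspidal base change to $K_1K_2$. It follows that $\Pi_2\simeq(\rho\otimes\eta_1^a)_{K_2}$ for some $a\in\{0,1\}$. For $v\in T$ and $u\mid v$ in $K_2$, we obtain
\[
(\rho\otimes\eta_1^a)_v\simeq\Pi_{2,u}\simeq\cj(\pi_v),
\]
which proves the claim.

If each of $\rho$ and $\rho\otimes\eta_1$ differed from $\cj(\pi_v)$ at some finite place, a set $T$ containing these two places would contradict the claim. So one of them satisfies \eqref{eq:conj}. Finally, there are only finitely many $\Pi_1$ as $\sigma$ varies, and each has two descents.
\end{proof}

\section{A weight of multiplicity three}

In this section $F$ is totally real and $\delta=0$. For odd $n$, let $\cO_n$ be the set of self-dual cuspidal representations of $\GL_n(\A_F)$ that have integral weights and satisfy condition (T) at every real place. They are algebraic, and of type $+1$ because $n$ is odd. In odd degree $\sigma_0$ is the untwisted action.

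\begin{theorem}\label{thm:three}
Let $\pi$ be as in Theorem~\ref{thm:C}. There is a finite set $S$ of places such that, for every $\sigma\in\Aut(\C)$, some cuspidal $\cj\pi$ satisfies \eqref{eq:conj} for all $\iota$ and all $v\notin S$. Only finitely many $\cj\pi$ occur.
\end{theorem}

\begin{proof}
We argue by induction on the odd integer $n$. The case $n=1$ is Weil's theorem, so let $n\ge3$.

Write $\pi\simeq\pi^\vee\otimes\chi$ and let $\omega$ be the central character of $\pi$. Both $\chi$ and $\omega$ are algebraic, and $\omega^2=\chi^n$. The algebraic character $\mu=\omega\chi^{-(n-1)/2}$ satisfies $\mu^2=\chi$ and $\mu^n=\omega$. Replacing $\pi$ by $\pi\otimes\mu^{-1}$, we may assume that $\pi\in\cO_n$ and that its central character is trivial.

Then $\pi$ is a generic parameter of coherent type for $\Sp_{n-1}$. Proposition~\ref{prop:main} gives its conjugate $\pi'_1\boxplus\dots\boxplus\pi'_r$, again of coherent type, and it remains to prove that $r=1$.

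Suppose that $r>1$. Each $\pi'_i$ is self-dual of type $+1$, has integral weights and satisfies (T). If its degree is odd, it has a weak $(\sigma^{-1})_0$-conjugate by induction.

If its degree $n_i$ is even, then the weight $0$ has even multiplicity at every place, since the weights are symmetric about $0$. By (T), $\pi'_i$ is then weakly regular. The representation $\pi'_i[1/2]$ is algebraic. It satisfies Definition~\ref{def:odd}(2) with $\chi=|\cdot|$, $w=-1$ and $\varepsilon=+1$, because $\chi_v(-1)=1=(-1)^{n_i-2}$. Theorem~\ref{thm:real} applies to it, and twisting back gives a weak $(\sigma^{-1})_0$-conjugate of $\pi'_i$.

Every $\pi'_i$ thus has a weak $(\sigma^{-1})_0$-conjugate, which contradicts Lemma~\ref{lem:cusp}.
\end{proof}

\section{Fields of rationality}

Let $\pi$ be as in Theorem~\ref{thm:A}, \ref{thm:B} or~\ref{thm:C}. Choose a finite set $S$ outside which $\pi$ is unramified and \eqref{eq:conj} holds for all $\sigma$. Let $E\subset\C$ be the field generated by the eigenvalues on $\pi$ of the $\Q$-valued spherical Hecke algebras at the places outside $S$.

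\begin{corollary}\label{cor:field}
The field $E$ is a totally real or CM number field. In the cases of Theorems~\ref{thm:A} and~\ref{thm:B}, $\pi_f$ has a model over $E$.
\end{corollary}

\begin{proof}
The restriction of $\sigma$ to $E$ is determined by $\cj\pi$. So only finitely many restrictions occur, and $E$ is a number field.

The integer $w=w(\pi)$ is determined by the sum of the weights, so $w(\cj\pi)=w$ for all $\sigma$. Write $c\in\Aut(\C)$ for complex conjugation. Since $\pi[w/2]$ and $(\cj\pi)[w/2]$ are unitary, for $v\notin S$ we have
\[
{}^{c\sigma}\pi_v\simeq(\cj\pi_v)^\vee[-w]\simeq\cj(\pi_v^\vee[-w])\simeq{}^{\sigma c}\pi_v.
\]
Hence $c\sigma=\sigma c$ on $E$. Also $c(E)=E$, because the Hecke eigenvalues of $\pi_v^\vee[-w]$ lie in $E$. So $E$ is totally real or CM.

In the cases of Theorems~\ref{thm:A} and~\ref{thm:B}, strong multiplicity one and \eqref{eq:conj} show that $\cj\pi_f\simeq\pi_f$ exactly when $\sigma$ fixes $E$. Thus $E$ is the field of rationality of $\pi_f$. For $\GL_n$ this is a field of definition \cite[Proposition 3.1]{Clo}.
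\end{proof}

\section{The group \texorpdfstring{$\SL_2$}{SL(2)}}

The following example rests on the phenomenon of $L$-indistinguishability found by Labesse and Langlands \cite{LL}. We give a direct proof with Whittaker functionals. For an additive character $\psi$, write $\psi^a(x)=\psi(ax)$.

\begin{lemma}\label{lem:whit}
Let $\rho$ be an irreducible generic representation of $\GL_2(\Q_p)$, and $\eta$ a character with $\eta^2=1$ and $\rho\simeq\rho\otimes\eta$. If a constituent of $\rho|_{\SL_2(\Q_p)}$ is both $\psi^a$-generic and $\psi^b$-generic, then $\eta(a)=\eta(b)$.
\end{lemma}

\begin{proof}
Let $\ell$ be a nonzero $\psi$-Whittaker functional. Choose an invertible operator $A$ with $A\rho(g)=\eta(\det g)\rho(g)A$. By uniqueness of $\ell$, we may scale $A$ so that $\ell\circ A=\ell$. The functional $\ell_a=\ell\circ\rho(\mathrm{diag}(a,1))$ spans the $\psi^a$-Whittaker functionals, and $\ell_a\circ A=\eta(a)\ell_a$.

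The restriction of $\rho$ to $\SL_2(\Q_p)$ is a direct sum without multiplicity \cite[\S2]{LL}, so $A$ acts on each constituent by a scalar. If the constituent is $\psi^a$-generic, then $\ell_a$ is nonzero on it and the scalar is $\eta(a)$.
\end{proof}

Let $\pi$ be the cuspidal representation of $\GL_2(\A_\Q)$ attached to the newform
\[
q\prod_{k\ge1}(1-q^{12k})^2
\]
of weight one and level $144$. Its coefficients are supported on the integers congruent to $1$ modulo $12$. Hence $\pi\simeq\pi\otimes\eta$, where $\eta$ is the character of $\Q(\sqrt3)$. Let $\tau$ be an irreducible constituent of the space of restrictions to $\SL_2(\A_\Q)$ of the forms in $\pi$. It is cuspidal, and $\tau_\infty$ is a limit of discrete series.

\begin{theorem}\label{thm:SL2}
If $\sigma(\sqrt3)=-\sqrt3$, then $\cj\tau_f$ is not the finite part of a cuspidal representation of $\SL_2(\A_\Q)$.
\end{theorem}

\begin{proof}
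Since $\tau$ is cuspidal, it has a nonzero Fourier coefficient for some nontrivial character $\psi$ of $\A_\Q/\Q$. Let $x=(x_p)\in\widehat\Z^\times$ be the value of the cyclotomic character at $\sigma$. Then $\sigma\circ\psi_p=\psi_p^{x_p}$, so $\cj\tau_p$ is $\psi_p^{x_p}$-generic. Moreover $\eta(x)=\sigma(\sqrt3)/\sqrt3=-1$.

Suppose that $\cj\tau_f$ is the finite part of a cuspidal representation. This representation has a nonzero Fourier coefficient for $\psi^a$, for some $a\in\Q^\times$. So $\cj\tau_p$ is also $\psi_p^a$-generic for every $p$. Lemma~\ref{lem:whit}, applied to $\cj\pi_p$, gives $\eta_p(a)=\eta_p(x_p)$. Since $\eta_\infty$ is trivial, the product formula yields
\[
1=\prod_{p<\infty}\eta_p(a)=\eta(x)=-1,
\]
a contradiction.
\end{proof}

\end{document}
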